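\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\tu}{\tilde u}
\newcommand{\N}{\mathcal N}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\DeclareMathOperator{\dv}{div}

\title{Structure of stationary one-phase free boundaries in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study critical points of the Alt--Caffarelli functional in $\R^n$, assuming nothing about minimality, stability, nondegeneracy or topology. We prove that outside a closed set of Hausdorff dimension at most $n-2$ the free boundary is an analytic hypersurface, near which the solution is either classical or the absolute value of a harmonic function. The bound is sharp. The theorem applies to limits of classical solutions and to the singular limits of combustion theory, whose free boundaries were known to be rectifiable.
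\end{abstract}

\maketitle

\section{Introduction.}

Let $\Omega\subseteq\R^n$ be open, $n\ge2$. The one-phase free boundary problem asks for a function $u\ge0$ with
\begin{equation}\label{FBP}
\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }F(u):=\del\{u>0\}\cap\Omega .
\end{equation}
Its solutions are the critical points of $\int|\nabla u|^2+1_{\{u>0\}}$. For minimizers, the theory begun by Alt and Caffarelli \cite{AC} shows that $F(u)$ is analytic outside a small singular set. The purpose of this paper is to prove such a theorem for all critical points.

We use the notion of critical point due to Weiss \cite{W1,W2}, in the form given in \cite{KW}. A \emph{variational solution} is a locally Lipschitz function $u\ge0$, harmonic in $\{u>0\}$, together with a Borel function $\chi:\Omega\to\{0,1\}$, $\chi\ge1_{\{u>0\}}$, such that
\begin{equation}\label{stat}
\int(|\nabla u|^2+\chi)\dv X-2\nabla u\cdot DX\,\nabla u=0\qquad\text{for all }X\in C^{0,1}_c(\Omega;\R^n).
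\end{equation}
(See \cite{DHN,Res} for results that remove the Lipschitz assumption.) This class contains the classical solutions and is closed under limits. It is to \eqref{FBP} what stationary integral varifolds are to minimal surfaces.

What distinguishes critical points from minimizers is the set
\[
\Sigma=\{y\in F(u):\ \{\chi=0\}\text{ has Lebesgue density zero at }y\}.
\]
At $y\in\Sigma$ the blow-ups are \emph{wedges} $s|x\cdot\nu|$, and we call $s=s(y)\ge0$ the \emph{slope} at $y$. Closeness to a wedge does not imply regularity. The double hairpin of Hauswirth, H\'elein and Pacard \cite{HHP} blows down to $|x_n|$, and its positive phase is two half-planes joined by a neck. Each wedge with $0<s<1$ is the blow-down of a solution whose zero phase is a periodic row of holes \cite{BSS}. Under Traizet's correspondence \cite{Tra} these examples become the catenoid and Scherk's surfaces.

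Jerison and Kamburov \cite{JK1,JK2} analyzed wedge points in the plane under a topological assumption, which limits the number of necks. In general, Weiss \cite{W2} showed that the wedge points of positive slope form a rectifiable set. Kriventsov and Weiss \cite{KW} then proved that all of $F(u)$ is rectifiable, with locally finite $\mathcal H^{n-1}$ measure. These results leave open whether $\Sigma$, which may be the entire free boundary, is smooth anywhere. Our main theorem answers this question.

\begin{theorem}\label{thm:main}
Let $u$ be a variational solution in $\Omega\subseteq\R^n$. There is a relatively closed set $S\subseteq F(u)$ of Hausdorff dimension at most $n-2$ such that every point of $F(u)\setminus S$ has a neighborhood in which either
\begin{enumerate}[(a)]
\item $F(u)$ is an analytic hypersurface, $u$ vanishes on one side of it, and $u$ solves \eqref{FBP} classically on the other, or
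\item $u=|h|$ for a harmonic function $h$ with $\nabla h\ne0$.
\end{enumerate}
\end{theorem}

The bound is attained by $|x_1x_2|$. It is also attained, near the origin, by the function $(-\log|x-e_1|)^++(-\log|x+e_1|)^+$ of two variables, which is a limit of classical solutions and has a singular point of slope one. Together with \cite[Theorems 1.3 and 1.4]{KW}, Theorem \ref{thm:main} gives the following.

\begin{corollary}
Let $u$ be a locally uniform limit of uniformly Lipschitz classical solutions of \eqref{FBP}, or of solutions of the combustion equation $\Delta u_\eps=\eps^{-1}\beta(u_\eps/\eps)$ as $\eps\to0$, with $\beta$ as in \cite[Theorem 1.4]{KW}. Then the conclusion of Theorem \ref{thm:main} holds, and $|\nabla h|\le1$ on $\{h=0\}$ in case (b).
\end{corollary}

The proof treats the slopes $s=0$, $s=1$ and $s\notin\{0,1\}$ separately. In the last case there is an $\eps$-regularity theorem: a single point of $\Sigma$ excludes all holes nearby.

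\begin{theorem}\label{thm:eps}
Given $s>0$, $s\neq1$, and $L<\infty$, there is $\delta>0$ with the following property. If $u$ is a variational solution in $B_2$ with $|\nabla u|\le L$, $\big|u-s|x_n|\big|\le\delta$ and $0\in\Sigma$, then $u=|h|$ in $B_{1/2}$ for a harmonic function $h$ with $\nabla h\ne0$.
\end{theorem}

The periodic examples show that the hypothesis $0\in\Sigma$ is needed, and the two tangent disks above show that $s\ne1$ is needed.

Most of the work concerns slope one, where two sheets of free boundary may touch, separate, or be joined by necks. There are two difficulties. The first is unique continuation. The sheets bound different domains, so their difference solves no local equation, and a curved interface admits no exact reflection. We use instead the fact that the zero phase acts as a double layer whose density, its thickness, is nonnegative. As in Pringsheim's theorem on power series, positivity prevents cancellation in certain Taylor coefficients. This yields a three-balls inequality, and then finite order of contact at every singular point (Theorem \ref{thm:ucp}). The second difficulty is that necks carry energy, so the linearized problem contains defect measures. We show that these have the sign required for a frequency formula (Proposition \ref{prop:sign}).

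The counterpart of Theorem \ref{thm:main} for stationary integral varifolds appears in the recent preprint \cite{OAI}, which is not used here. Sheets that touch also occur for minimizers of the two-phase problem, where there are no necks \cite{DSV}. Ferreri, Spolaor and Velichkov bound the branching set of such minimizers in the plane \cite{FSV2}, and in all dimensions under an analytic separation condition \cite{FSV1}. Necks of stable solutions are studied in \cite{CFFS}.

Several of our tools are borrowed. The frequency formula of Section \ref{sec:deg} and the use of one-dimensional limits there come from \cite{VW,KW}, and the bound for the points of slope zero was suggested in \cite[Section 3.1]{KW}. The control of tangential and radial derivatives at a point of highest density follows Simon's work on cylindrical cones \cite{Sim}. Lemma \ref{lem:cover} is a variant of the counting argument in \cite{CN}.

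\subsection{Outline of the paper.}
Sections \ref{sec:prelim} and \ref{sec:deg} dispose of the points outside $\Sigma$ and the points of slope zero. Section \ref{sec:comp} derives the identities that compare $u$ with $|h|$, and Section \ref{sec:eps} proves Theorem \ref{thm:eps}. For slope one we prove decay estimates in Section \ref{sec:decay}, unique continuation in Section \ref{sec:ucp}, and the sign of the defect in Section \ref{sec:necks}. Section \ref{sec:dim} completes the proof of Theorem \ref{thm:main}.

\section{Notation.}

We assume $n\ge3$; the case $n=2$ follows by adding a dummy variable. Write $x=(x',x_n)$, $P=\{x_n=0\}$ and $Z=\{\chi=0\}$. The gradient in $x'$ is $\nabla'$, and ``even'' and ``odd'' refer to the variable $x_n$. Dimension means Hausdorff dimension. Set
\[
\f=(1-|x|^2)_+^4,\qquad \omega=8(1-|x|^2)_+^3,\qquad Rw=x\cdot\nabla w-w,
\]
so that $\nabla\f=-\omega x$. Let $w_{y,r}(x)=w(y+rx)/r$ and $\|w\|_r=\|w_{0,r}\|_{L^2(B_1)}$. \emph{A quantity or property defined for $B_1$ is attached to $B_r(y)$ by applying it to these rescalings.} Constants $C,c$ may depend on $n$, on the Lipschitz constant $L$ of $u$, and on the slope $s$ under discussion.

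\section{Preliminaries.}\label{sec:prelim}

We recall some facts from \cite[Theorem 1.2 and Section 3]{KW}. A variational solution satisfies
\begin{equation}\label{usq}
\Delta u^2=2|\nabla u|^2 .
\end{equation}
On a connected domain, either $u\equiv0$ and $\chi$ is constant, or $Z=\{u=0\}$ up to a null set. A locally bounded, uniformly Lipschitz sequence of variational solutions has a subsequence converging to a variational solution, with $u_j\to u$ locally uniformly and in $H^1_{\rm loc}$, and $\chi_j\to\chi$ in $L^1_{\rm loc}$.

Let $W(y,r)$, $H(y,r)$, $I(y,r)$ be the quantities attached to $B_r(y)$ by
\[
W=\int(|\nabla u|^2-1_Z)\f-H,\qquad H=\int u^2\omega,\qquad I=\int u\,Ru\,\omega .
\]
From \eqref{usq}, and \eqref{stat} with $X=\f x$, we get Weiss' monotonicity formula in the form
\begin{equation}\label{weiss}
r\del_rW=2\int(Ru_{y,r})^2\omega,\qquad r\del_rH=2I,\qquad W\le I .
\end{equation}
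If $u(y)=0$, then the blow-ups at $y$ are homogeneous of degree one, the density $\Theta(y)$ of $\chi$ exists, and $W(y,0+)=(\Theta(y)-1)\int\f$. Thus $\Theta$ is upper semicontinuous on zero sets, jointly in $u$ and $y$, and $W(y,\cdot)\ge0$ for $y\in\Sigma$. For a solution that depends on one variable, \eqref{stat} says that $\chi-|\nabla u|^2$ is constant.

\begin{lemma}\label{lem:basic}
Let $(u_j,\chi_j)\to(u,\chi)$ as above.
\begin{enumerate}[(a)]
\item If $u=\chi=0$ near $y$, then $u_j=0$ in a fixed neighborhood of $y$ for large $j$.
\item If $u=x_n^+$ near $0$, then in a fixed neighborhood of $0$, $u_j$ satisfies Theorem \ref{thm:main}(a) for large $j$, and $\nabla u_j\to e_n$ uniformly on $\{u_j>0\}$.
\item The points of $F(u)\setminus\Sigma$ where Theorem \ref{thm:main}(a) fails form a set of dimension at most $n-2$.
\item All blow-ups at $y\in\Sigma$ are wedges with the same slope.
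\end{enumerate}
\end{lemma}

\begin{proof}
Points of $F(u)$ touched by a ball from $\{u>0\}$ are dense in $F(u)$, and their blow-ups are nonzero by Hopf's lemma. By the Faber--Krahn inequality on the sphere, $\Theta\ge1/2$ at these points, and hence on all of $F(u)$. Semicontinuity now gives (a).

In (b) we have $1/2\le\Theta<1$ on $F(u_j)$ near $0$. A blow-up at a point touched by a ball from either side is positive in a half-space or vanishes in one. So it is one-dimensional, and it must be $(x\cdot\nu)^+$. Hence $u_j$ is a viscosity solution, and it is flat by (a). Now (b) follows from \cite{Caf,KN}. By (b), the points in (c) have no one-dimensional blow-up, so (c) is the standard stratification theorem \cite{Wh}.

In (d) a blow-up has $\chi\equiv1$. At each of its zeros $z$ we have $W(z,0+)=0=W(z,\infty)$, so it is homogeneous about $z$. Its zero set is therefore a linear subspace along which it is invariant. Subspaces of codimension two or more are removable, so the blow-up is a wedge. The slope is determined by $H(y,0+)$, which exists because $I\ge0$.
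\end{proof}

\begin{lemma}\label{lem:cover}
Let $G_k\subseteq\R^n$, $k\ge0$. Suppose that for each dyadic cube $Q$ of side $\ell(Q)=2^{-k}$, the set $G_k\cap Q$ is covered by dyadic cubes $Q_i\subsetneq Q$ with $\sum\ell(Q_i)^\beta\le\ell(Q)^\beta$. Let $Y_\eta$ be the set of $x$ such that, for infinitely many $N$, $x\notin G_k$ for at most $\eta N$ values $k\le N$. Then $\dim Y_\eta\le\beta+o(1)$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Start from a unit cube and descend at random. From $Q$, move to each child with probability $2^{-n}\eta$ and to each $Q_i$ with probability $(1-\eta)(\ell(Q_i)/\ell(Q))^\beta$; otherwise stop. For $x\in Y_\eta$, consider the path of cubes containing $x$ that makes the second kind of move exactly when $x\in G_k$. For $N$ as in the statement, let $N'\ge N$ be the first generation at or beyond $N$ on this path. The path reaches it with probability at least $(2^{-n}\eta)^{\eta N}(1-\eta)^N2^{-\beta N'}\ge2^{-\beta'N'}$, where $\beta'=\beta+o(1)$. At most $2^{\beta'N'}$ cubes of generation $N'$ are visited with such a probability, and $x$ lies in one of them for infinitely many $N'$. Hence $\dim Y_\eta\le\beta'$.
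\end{proof}

For $\beta>n-2$ the hypothesis holds if $G_k\cap Q$ lies within distance $\delta\ell(Q)$ of an $(n-2)$-plane, with $\delta=\delta(\beta)$ small. If a set in a ball of radius $r$ is not within $\delta r$ of such a plane, then starting from any of its points $y_0$ we can choose $y_1,\dots,y_{n-1}$ in it, each at distance at least $\delta r$ from the affine span of the previous ones. We call such points \emph{$\delta$-independent}.

\section{Degenerate points.}\label{sec:deg}

The next lemma will be applied to $u$ here and to a linearized solution in Section \ref{sec:dim}.

\begin{lemma}\label{lem:freq}
Let $w\in H^1_{\rm loc}(\Omega)$ and $K\subseteq\Omega$, and define $H$ and $I$ using $w$. Assume that $\Delta w^2=2|\nabla w|^2$ in $\Omega$, or else that $K\subseteq P$ and this identity holds off $P$. Suppose that for each $y\in K$ there is a function $W(y,r)$ such that, for small $r$,
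\[
H>0,\qquad0\le W\le I,\qquad r\del_rW\ge2\int(Rw_{y,r})^2\omega\quad\text{as distributions}.
\]
Then $M=W/H$ satisfies
\begin{equation}\label{freq}
r\del_rM\ge\frac2H\int(Rw_{y,r}-Mw_{y,r})^2\omega\ge2\Big(\frac IH-M\Big)^2,
\end{equation}
we have $\log H/\log r\to2M(y,0+)$ as $r\to0$, and $\{y\in K:M(y,0+)>0\}$ has dimension at most $n-2$.
\end{lemma}

\begin{proof}
We have $r\del_rM\ge2H^{-1}\int(Rw_{y,r})^2\omega-2MI/H$, which exceeds the middle term of \eqref{freq} by $2M(I/H-M)\ge0$. The second inequality is Cauchy--Schwarz. The limit follows from \eqref{freq} and $r\del_r\log H=2I/H$.

Fix $m_0,\delta>0$. For any $\eta>0$, the set where $m_0\le M(y,0+)\le1/m_0$ is a countable union of sets $K'$ on which $|M(y,r)-m|\le\eta$ for all $r\le r_0$, with $m$ and $r_0$ constant. By Lemma \ref{lem:cover} it suffices to show that, for small $\eta$, no set $K'\cap B_r(y_0)$ with $r\le r_0/100$ contains $\delta$-independent points $y_0,\dots,y_{n-1}$.

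Suppose this fails along a sequence $\eta\to0$. Normalize so that $y_0=0$, $r=1$, the $y_i$ span $P$, and $\int_{B_4}w^2=1$. By \eqref{freq}, $H(0,\cdot)$ is doubling, so $\int_{B_{20}}w^2\le C$. Integrating \eqref{freq} over $8<r<16$ gives $(x-y_i)\cdot\nabla w-(1+m)w\to0$ in $L^2(B_6)$. Thus
\[
\nabla'w\to0,\qquad x_n\del_nw-(1+m)w\to0\qquad\text{in }L^2(B_6).
\]
Along a subsequence, $w$ therefore converges in $H^1_{\rm loc}(B_6\setminus P)$ to $c_\pm|x_n|^{1+m}$, with $m\ge m_0$. The identity $\Delta w^2=2|\nabla w|^2$ passes to the limit off $P$ and forces $c_\pm=0$. Now multiply the second displayed relation by $w$, and integrate by parts in $x_n$ over $\{|x'|<4,\ |x_n|<t\}$ for $t$ slightly larger than $4$. This gives $\int_{B_4}w^2\to0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:deg}
The points of $\Sigma$ with slope zero form a set of dimension at most $n-2$.
\end{prop}

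\begin{proof}
By Lemma \ref{lem:freq} we need only consider points with $M(y,0+)=0=H(y,0+)$. At such a point no bound $W\le Cr^c$ with $c>0$ can hold. Indeed, since $H\ge r^{o(1)}$, it would give $M\le Cr^{c/2}$. Then \eqref{freq} would give $\int_0(I/H)\,dr/r<\infty$, and so $H(y,0+)>0$. Let $r_k=\sqrt n\,2^{-k}$ and
\[
G_k=\{y\in\Sigma:\ W(y,r_k)>(1-\eta_0)W(y,8r_k)\}.
\]
We have just shown that, for any $\eta_0>0$, our points lie in every $Y_\eta$.

Add \eqref{stat} with $X=x_n\f e_n$ to \eqref{usq} tested with $\f$. With $a=x_n\del_nu-u$, the result is
\[
W+2\int|\nabla'u|^2\f+\int_Zx_n^2\omega=\int\big(x_n^2|\nabla'u|^2-a^2-2a\,x'\cdot\nabla'u\big)\omega\le C\int_{B_1}|\nabla'u|^2 .
\]
Let $Q$ have side $2^{-k}$, and choose $y_0\in G_k\cap Q$ where $W(\cdot,r_k)$ is at least half of its supremum over that set. Suppose $y_0,\dots,y_{n-1}\in G_k\cap Q$ are $\delta$-independent, and rotate so that their span is parallel to $P$. The differences of the functions $(x-y_i)\cdot\nabla u-u$ control $\nabla'u$. So \eqref{weiss} gives
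\[
0<W(y_0,r_k)\le C_\delta\sum_i\big(W(y_i,8r_k)-W(y_i,4r_k)\big)\le C_\delta\,\eta_0W(y_0,r_k),
\]
which is impossible for small $\eta_0$. Now apply Lemma \ref{lem:cover}.
\end{proof}

\section{Comparison with harmonic functions.}\label{sec:comp}

Fix $s>0$, and let $u\not\equiv0$ be a variational solution in $B_2$ with $u$ and $|\nabla u|$ bounded by a constant. Interior estimates give the scale-invariant bounds $u|D^2u|+u^2|D^3u|\le C$ in $B_1$. Fix a smooth odd nondecreasing function $\sigma$ with $\sigma=1$ on $[s/2,\infty)$, and give $u$ a sign by setting
\[
\tu=u\,\sigma(\del_nu).
\]
Then $\tu$ is Lipschitz, and $\tu=\pm u$ outside $\N=\{u>0,\ |\del_nu|\le s/2\}$.

For a harmonic function $h$, let $\Pi$ be the projection onto $(\nabla h)^\perp$, and put
\begin{gather*}
v=\tu-h,\qquad q=|\nabla h|^2-1,\qquad f=1_{\{u>0\}}\min_\pm|\nabla u\mp\nabla h|^2,\qquad\tau=|\Pi\nabla u|^2,\\
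A=\nabla u\otimes\nabla u-\nabla\tu\otimes\nabla\tu+\nabla v\otimes\nabla v,\qquad p=\operatorname{tr}A-1_Z,\qquad T=p\,\mathrm{Id}-2A,\\
\Psi=u^2-\tu^2+v^2,\qquad\eps(h)=\int_{B_1}(f+1_Z+|v|).
\end{gather*}
We write $\eps(h;B)$ for other balls. Changing $h$ to $g$ changes $f$ to at most $2f+2|\nabla h-\nabla g|^2$.

Call $h$ \emph{$\kappa$-flat} if $\|h-sx_n\|_{C^3(B_1)}\le\kappa$. In this section $h$ is $\kappa$-flat and $\eps(h)\le\eps$, where $\kappa$ and $\eps$ are small. The following facts are immediate.
\begin{itemize}
\item On $Z$ we have $\nabla v=-\nabla h$ and $p=q$.
\item On $\{u>0\}$ we have $\Pi A\Pi=\Pi\nabla u\otimes\Pi\nabla u$ and $\tau+|\nabla v|^2+|A|+1_\N\le Cf$.
\item Near a point where $u>0$ and $f$ is small, $v$ is harmonic and $f=p=|\nabla v|^2$.
\end{itemize}
Since $v$ is Lipschitz, and $f\ge c$ on $B_{cu(x)}(x)$ for $x\in\N$,
\begin{equation}\label{sup}
\sup_{B_1}|v|+\sup_{\N\cap B_1}u\le C\eps^{1/(n+1)} .
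\end{equation}
So $v$ is harmonic where $|h|>C\eps^{1/(n+1)}$. Let $\alpha=1/(4n+4)$. Where $|h|$ and $1-|x|$ both exceed $\eps^\alpha$, interior estimates give $f\le C\eps^{3/2}$. It follows that
\begin{equation}\label{layer}
\int_{B_1}|\Psi|+(1-|x|)(u+|h|)(f+1_Z)\le C\eps^{1+\alpha}.
\end{equation}

\begin{lemma}
Let $X$ be Lipschitz and $\zeta$ be $C^2$, both supported in $\overline{B_1}$, and let $b=(1+|\nabla h|^{-2})/2$. Then
\begin{gather}
\int T:DX=2\int\nabla v\cdot\nabla(X\cdot\nabla h),\label{id1}\\
T:DX=\dv(qX)-2\nabla h\cdot\nabla(X\cdot\nabla h)\quad\text{on }Z,\label{idZ}\\
2\int(p+1_Z)\zeta=\int\Psi\Delta\zeta-2\int\nabla v\cdot\nabla(h\zeta),\label{id2}\\
\int(p+2\tau)\zeta=\int\Psi\Delta\zeta-\int h\,T:D\Big(\frac{\zeta\nabla h}{|\nabla h|^2}\Big),\label{id3}\\
\int\nabla v\cdot\nabla\zeta=-\int_Z\nabla h\cdot\nabla(b\zeta)+\int(V_1\cdot\nabla\zeta+V_0\zeta),\label{id4}
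\end{gather}
where $V_0,V_1$ do not depend on $\zeta$ and $|V_0|+|V_1|\le Cf$.
\end{lemma}

\begin{proof}
Let $T_0(a)=|a|^2\mathrm{Id}-2a\otimes a$. Then $T_0(\nabla u)-1_Z\mathrm{Id}=T+T_0(\nabla h)+T_1$, where
\[
T_1=2(\nabla h\cdot\nabla v\,\mathrm{Id}-\nabla h\otimes\nabla v-\nabla v\otimes\nabla h).
\]
Since $\dv T_0(\nabla h)=0$ and $\dv T_1=-2\nabla h\,\Delta v$, \eqref{stat} gives \eqref{id1}. On $Z$ we have $T=q\,\mathrm{Id}-2\nabla h\otimes\nabla h$, which gives \eqref{idZ}. For \eqref{id2}, subtract $\Delta h^2=2|\nabla h|^2$ from \eqref{usq} and use $u^2-h^2=\Psi+2hv$. The component of $T$ in the direction $\nabla h$ is $2\tau-p-2\cdot1_Z$. So \eqref{id1} with $X=h\zeta\nabla h/|\nabla h|^2$, combined with \eqref{id2}, gives \eqref{id3}. Finally, $X=\zeta\nabla h/|\nabla h|^2$ gives \eqref{id4}.
\end{proof}

Let $G=c|x|^{2-n}$ be the fundamental solution of $-\Delta$. Define $N_\rho(x)$ as the right side of \eqref{id4} with $\zeta=G(x-\cdot)$ and with the integrals restricted to $B_\rho$. Put
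\[
g_\rho=\tu-N_\rho,\qquad\mu(\rho)=\rho^{-n}\int_{B_\rho}(f+1_Z).
\]
Then $g_\rho$ is harmonic in $B_\rho$, and $\int_{B_\rho}|N_\rho|\le C\rho^{n+1}\mu(\rho)$. For $0<\theta\le1/2$, the rescaled $C^3$ norm of $g_\rho-h$ on $B_{(1-\theta)\rho}$ is therefore at most $C\theta^{-C}\eps(h;B_\rho)$, and
\begin{equation}\label{repl}
\eps(g_\rho;B_{(1-\theta)\rho})\le C\mu(\rho)+C\theta^{-C}\eps(h;B_\rho)^2 .
\end{equation}

Next we show that the tangential energy $\tau$ controls $f$. When $s\ne1$ it controls the zero phase too. Accordingly, set $\bar f=f$ if $s=1$, and $\bar f=f+1_Z$ if $s\ne1$. We use the Lipschitz vector field
\[
V=\tu\,\big(2\del_nv\,\nabla v-|\nabla v|^2e_n\big).
\]
The expression in parentheses is divergence free where $v$ is harmonic. Hence $|V|\le Cuf$, $|\dv V|\le Cf$, and
\begin{equation}\label{rellich}
\dv V=s(f-2\tau)+O\big((\kappa+\sqrt f)f\big)\qquad\text{where $f$ is small.}
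\end{equation}

\begin{lemma}\label{lem:tang}
For Lipschitz $\zeta\ge0$ supported in $\overline{B_1}$,
\[
\int\bar f\zeta\le C\int\tau\zeta+C\int uf|\nabla\zeta|+C\eps^{1/n}\operatorname{Lip}(\zeta)\int_{B_1}\bar f .
\]
\end{lemma}

\begin{proof}
Fix a small $\eta_0$ and let $\mathcal B=\{\bar f>\eta_0\}$. Testing \eqref{rellich} with $\zeta$ gives the inequality with an extra term $C\int_{\mathcal B}\zeta$. Fix $\delta\ll\eta_0$, with $\delta\ll(s-1)^2$ if $s\neq1$. We claim that for each $\eta>0$, every sufficiently small ball $B$ on which $\bar f$ has average $\delta$ satisfies
\begin{equation}\label{stop}
|\mathcal B\cap B|\le\eta\int_B\bar f+C_\eta\int_B\tau .
\end{equation}
If not, rescale a sequence of counterexamples. The limit is a one-dimensional variational solution or, if the rescaled functions tend to infinity, an affine function after constants are subtracted. The functions $\bar f$ converge in $L^1$, and in the limit $\nabla h$ and $\chi-|\nabla u|^2$ are constant. If $\chi\equiv1$, then $\bar f$ is constant and equal to $\delta$. Otherwise $|\nabla u|=\chi$. This gives $\bar f\le C\kappa^2$ if $s=1$, and contradicts the choice of $\delta$ if $s\ne1$. So $\bar f\le\eta_0/2$ in the limit, and $|\mathcal B\cap B|/|B|\to0$. This contradiction proves \eqref{stop}.

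Almost every point of $\mathcal B$ at distance at least $C\eps^{1/n}$ from $\del B_1$ is the center of a ball of radius at most $C\eps^{1/n}$ on which $\bar f$ has average $\delta$. Sum \eqref{stop} over a Besicovitch subcover, weighted by $\zeta$. The oscillation of $\zeta$ on the balls and the points near $\del B_1$ produce the last term in the lemma. For small $\eta$ the term $C\eta\int\bar f\zeta$ is absorbed.
\end{proof}

The next lemma says that tangential energy cannot decay quickly towards a point. Let $m(r)$ be the quantity attached to $B_r$ by $\int\tau\f$. The failure of $h$ to satisfy the free boundary condition is measured by
\[
d(h)=\sup\{|q|+|\Pi\nabla q|:\ x\in B_1,\ h(x)=0\}.
\]
Note that $|q|+|\Pi\nabla q|\le d(h)+C\kappa|h|$ in $B_1$.

\begin{lemma}\label{lem:doub}
If $s=1$, assume also that $d(h)\le\eps$. Then
\[
\int\bar f\f\le Cm(1)+C\eps^{1+\alpha},\qquad m'(1)\le\tfrac14m(1)+C\eps^{1+\alpha}.
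\]
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{lem:tang} and \eqref{layer}, and so does its analogue with weight $\omega$. For the second, take $X=\f\,\Pi x$ in \eqref{id1}, so that the right side vanishes. Let $\zeta=(n-1)\f-|x|^2\omega$. Since $|x-\Pi x|\le C(\kappa+|h|)$,
\[
T:DX=p\zeta-2\tau\f+2\omega(\nabla u\cdot\Pi x)^2+O\big((\kappa+|h|)\omega f\big)\qquad\text{off }Z.
\]
On $Z$, \eqref{idZ} shows that $T:DX-p\zeta$ is $O((\kappa+|h|)\omega)$, and that it is $O((\eps+|h|)\omega)$ if $s=1$. By \eqref{id3} and \eqref{layer}, $\int p\zeta=-2\int\tau\zeta+O(\eps^{1+\alpha})$. Dropping the square, we find
\[
m'(1)=\int\tau(|x|^2\omega-n\f)\le C\kappa\int\bar f\omega+C\eps^{1+\alpha}\le C\kappa\int\tau\omega+C\eps^{1+\alpha}.
\]
Finally, $\omega=8\f+|x|^2\omega$, so $\int\tau\omega=m'(1)+(n+8)m(1)$.
\end{proof}

\section{Wedge points of slope different from one.}\label{sec:eps}

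\begin{proof}[Proof of Theorem \ref{thm:eps}]
By compactness, $\eps_0=\eps(sx_n)$ is as small as we wish.

\textbf{Step 1.} Let $h$ be affine and flat, with $\eps=\eps(h)$ small. Expanding the definition of $W$ gives
\begin{equation}\label{Wexp}
W(0,1)=\int(p\f-\Psi\omega)-\int\big(h(0)^2+2h(0)v\big)\omega .
\end{equation}
Here $W\ge0$, and $h(0)=-v(0)$ is bounded by \eqref{sup}. So \eqref{id3} and \eqref{layer} give $m(1)\le C\eps^{1+\alpha}$, and hence $\mu(1/2)\le C\eps^{1+\alpha}$. The affine part $\ell$ of $g_{1/2}$ at the origin then satisfies
\[
\eps(\ell;B_\lambda)\le C\lambda\eps+C_\lambda\eps^{1+\alpha}\le\lambda^{1/2}\eps
\]
for a small fixed $\lambda$. By iteration, for each $r\le1$ there is an affine $\ell_r$, $C\eps_0$-flat in $B_r$, with $\eps(\ell_r;B_r)\le C\eps_0r^{1/2}$.

\textbf{Step 2.} Let $e_0(r)$ be the infimum of $\eps(h;B_r)$ over all harmonic $h$ in $B_r$. A nearly optimal $h$ is close to $\ell_r$, so it is flat in $B_\rho$ for $\lambda r\le\rho\le r/2$. Here $\lambda$ is a new small constant, and $\eps_0$ is small depending on $\lambda$. Comparing $h$ with a nearly optimal function for $B_{2\lambda r}$ gives $m(\lambda r)\le Ce_0(2\lambda r)+C_\lambda e_0(r)^2$. Integrate Lemma \ref{lem:doub} from $\lambda r$ to $r/2$, and apply \eqref{repl} with $\rho=r/4$. This gives
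\[
e_0(r/8)\le C\lambda^{-1/4}e_0(2\lambda r)+C_\lambda e_0(r)^{1+\alpha}.
\]
By Step 1, $S_0=\sup_{r\le1/8}r^{-1/2}e_0(r)\le C\eps_0$. The last inequality yields $S_0\le C\lambda^{1/4}S_0+C_\lambda(S_0+e_0(1))^{1+\alpha}$. Hence $e_0(1/8)\le Ce_0(1)^{1+\alpha}$.

\textbf{Step 3.} Let $h$ be any flat harmonic function with $\eps=\eps(h)$ small. By Step 2 and Lemma \ref{lem:doub},
\[
m(1)\le Cm(1/16)+C\eps^{1+\alpha}\le Ce_0(1/8)+C\eps^{1+\alpha}\le C\eps^{1+\alpha}.
\]
Thus $\mu(1-\theta)\le C\theta^{-4}\eps^{1+\alpha}$, and \eqref{repl} gives $\eps(g_{1-\theta};B_{(1-\theta)^2})\le C\theta^{-C}\eps^{1+\alpha}$. The same holds in $B_r$ for $1/2\le r\le1$. Iterate from $h=sx_n$, with $\theta=2^{-j-4}$ at step $j\ge0$. The radii stay above $3/4$ and the errors tend to zero superexponentially, so the successive harmonic functions stay flat and converge. Their limit $h$ has $\eps(h;B_{1/2})=0$. Hence $\tu=h$, $\N$ is null, and $u=|h|$ in $B_{1/2}$.
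\end{proof}

\section{Decay at wedge points of slope one.}\label{sec:decay}

From now on $s=1$. We need the quadratic excess
\[
E(h;B_1)^2=\int_{B_1}(f+v^2).
\]
Let $h$ be flat in $B_2$ and $E=E(h;B_2)$. We have $\del_nv\le-1/2$ on $Z$, and $|\del_nv|\le C\sqrt f$ elsewhere. So on a vertical segment, both the length of $Z$ and $\sup|v|$ are bounded by the endpoint values of $|v|$ and the integral of $\sqrt f$. Averaging over endpoints with $1<|x_n|<3/2$, we obtain
\begin{equation}\label{col}
\eps(h;B_1)\le CE,\qquad\int_{|x'|<1}\sup_{|x_n|<1}v^2\,dx'+\int_{Z\cap B_1}|h|\le CE^2 .
\end{equation}
Let $W_h(r)$ be the quantity attached to $B_r$ by $\int(p\f-\Psi\omega)$.

\begin{lemma}\label{lem:Wh}
If $h$ is $\kappa$-flat in $B_2$ and $h(0)=0$, then
\[
W_h'(1)\ge2\int_{\{u>0\}\setminus\N}(Rv)^2\omega-C\big(\kappa E^2+d(h)E\big).
\]
If $h$ is linear, then $W_h=W(0,\cdot)$ and the last term can be omitted.
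\end{lemma}

\begin{proof}
The linear case follows from \eqref{Wexp} and \eqref{weiss}. In general,
\[
W_h'(1)=-\int p\dv(\f x)-\int(x\cdot\nabla\Psi-2\Psi)\omega .
\]
Take $X=\f\,(x-Rh\,\nabla h/|\nabla h|^2)$. Then $X\cdot\nabla h=h\f$, and $X-\f x=O(\kappa)$ in $C^1$. Combining \eqref{id1}, \eqref{idZ} and \eqref{id2}, we get
\[
W_h'(1)=2\int_{\{u>0\}}(x\cdot Ax-x\cdot\nabla\Psi+\Psi)\omega-2\int_Zh\,Rh\,\omega
\]
up to an error $C\kappa\int_{B_1}f+C\int_{Z\cap B_1}(d(h)+\kappa|h|)$. The first integrand equals $((Ru)^2-2Rh\,R\tu+(Rh)^2)\omega$. This is $(Rv)^2\omega$ off $\N$, and it is at least $-C\kappa$ on $\N$. Now use $|Rh|\le C\kappa$ and \eqref{col}.
\end{proof}

\begin{prop}\label{prop:lin}
Let $u_j$ be uniformly Lipschitz variational solutions in $B_4$ with $0\in\Sigma(u_j)$. Let $h_j$ be harmonic, with $h_j(0)=0$, $h_j\to x_n$ in $C^3(B_2)$, and $E(h_j;B_2)\le E_j\to0$. Assume that either
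\begin{enumerate}[(i)]
\item the $h_j$ are linear, or
\item $d(h_j)=o(E_j)$ and $E(h_j;B_r)\le Cr^\gamma E_j$ for all $r\le2$ and some $\gamma>0$.
\end{enumerate}
Then, along a subsequence, $v_j/E_j\to\bar w=\psi+w$ in $L^2(B_1)$. Here $\psi$ is even and harmonic with $\psi(0)=0$, while $w$ is odd, and is harmonic and $H^1$ on each side of $P$. The functions $f_j/E_j^2$, $p_j/E_j^2$, $\tau_j/E_j^2$ converge as measures in $B_1$. If $\mathbf f,\mathbf p,\boldsymbol\tau$ denote the restrictions of the limits to $P$, and gradients of $w$ are taken off $P$, then:
\begin{enumerate}[(a)]
\item The upper trace of $w$ on $P$ is $-\frac12\lim1_{Z_j}/E_j\le0$.
\item $\mathbf p+2\boldsymbol\tau=\Delta w^2-2|\nabla w|^2$.
\item The quantity $W_w(r)$ attached to $B_r$ by $\int|\nabla w|^2\f+\mathbf p(\f)-\int w^2\omega$ satisfies $W_w\ge0$ and $rW_w'\ge2\int(Rw_{0,r})^2\omega$.
\item $\limsup E(h_j;B_{r/2})/E_j\le C\|\bar w\|_r$ for $r<1$.
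\item $\inf\{\|\bar w-\ell\|_r:\ell\text{ linear}\}\le Cr^{\gamma_0}$, where $\gamma_0=\gamma_0(n)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
The convergence of $v_j/E_j$ is smooth off $P$, and it holds in $L^2(B_1)$ by \eqref{col}. Off $P$ the three measures are $|\nabla\bar w|^2$, $|\nabla\bar w|^2$ and $|\nabla'\bar w|^2$. The contribution of $Z_j$ to $p_j/E_j^2$ tends to zero in case (ii), by \eqref{col}. In case (i) it has one sign, and it is locally bounded by \eqref{id3} and \eqref{col}. Dividing \eqref{id4} by $E_j$ gives $\int\bar w\Delta\zeta=\lim E_j^{-1}\int_{Z_j}\del_n\zeta$. So $\psi$ is harmonic and (a) holds.

Divide \eqref{id3} by $E_j^2$, with $\zeta$ even. The term $u_j^2-\tu_j^2$ disappears in the limit by \eqref{sup}. So does the last integral over $Z_j$, by \eqref{col}, because there $T\to-2e_n\otimes e_n$ and $\del_n\zeta\to0$. On each side of $P$ we have Rellich's identity $\int T_0(\nabla\bar w):D(x_n\zeta e_n)=0$. The limit of \eqref{id3} therefore reads
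\[
(\mathbf p+2\boldsymbol\tau)(\zeta)+\int(|\nabla\bar w|^2+2|\nabla'\bar w|^2)\zeta=\int\bar w^2\Delta\zeta+\int(|\nabla\bar w|^2-2(\del_n\bar w)^2)\zeta .
\]
The cross terms of $\psi$ and $w$ vanish by parity, and the terms quadratic in $\psi$ cancel. This gives (b).

The limit of $W_{h_j}/E_j^2$ is $W_w+W_\psi$, where $W_\psi$ is attached to $B_r$ by $\int|\nabla\psi|^2\f-\int\psi^2\omega$. It is nonnegative. In case (i) this holds because $0\in\Sigma$. In case (ii) we have $W_{h_j}(0+)=0$, and the errors in Lemma \ref{lem:Wh} integrate to $o(E_j^2)$. Since $rW_\psi'=2\int(R\psi_{0,r})^2\omega$, Lemma \ref{lem:Wh} gives the differential inequality in (c). So $W_\psi\ge-W_w$ is bounded below as $r\to0$. This forces $\psi(0)=0$, and then $W_\psi(0+)=0$ and $W_w(0+)\ge0$. This proves (c).

Let $w_c=w-cx_n$. Testing (b) with $\f$ gives, for $c=0$,
\begin{equation}\label{cacc}
W_w+2\boldsymbol\tau(\f)+\int|\nabla w_c|^2\f=\int w_c^2(\Delta\f-\omega),
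\end{equation}
on every $B_r$, $r<1$, after rescaling. The identity holds for all $c$, because Green's formula gives $\int w\,x_n(\Delta\f-\omega)=\int\f\,\del_nw$ on each side of $P$, and likewise with $x_n$ in place of $w$. Now (d) follows from \eqref{cacc} and Lemma \ref{lem:tang}.

To prove (e), let $a(r)=\inf_c\|w_c\|_r^2$. For each $\eta>0$ and all $c$ we have the scale-invariant inequality
\[
a(1)\le C_\eta\int_{B_1}(Rw)^2+\eta\int_{B_1}|\nabla w_c|^2 .
\]
Otherwise compactness produces an $H^1$ harmonic function in the upper half-ball that is homogeneous of degree one, has nonpositive trace, and is not a multiple of $x_n$. Green's formula on the hemisphere, against $x_n$, shows that the trace has integral zero. So the trace vanishes and the function is a multiple of $x_n$, a contradiction.

With \eqref{cacc} and (c) we obtain
\[
a(r)\le C\big(W_w(4r)-W_w(2r)\big)+\tfrac12a(2r),\qquad0\le W_w(r)\le Ca(r).
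\]
Summing, we see that $S_0(\rho)=\sum_{i\ge0}a(2^{-i}\rho)$ is finite and satisfies $S_0(\rho)\le C(S_0(4\rho)-S_0(\rho))$. Hence $a(r)$ decays like a power of $r$. Since $\psi$ is harmonic and $\psi(0)=0$, (e) follows.
\end{proof}

\begin{prop}\label{prop:decay}
There are $\kappa,\gamma>0$ with the following property. Let $0\in\Sigma$ and $E_0=E(x_n;B_1)\le\kappa$.
\begin{enumerate}[(a)]
\item There is a linear $\ell$ with $|\nabla\ell-e_n|\le CE_0$ and $E(\ell;B_r)\le Cr^{2\gamma}E_0$ for $r\le1$. In particular, $|\ell|$ is the unique blow-up at $0$.
\item If $|\nabla\ell|=1$ and $h=\ell+O(|x|^2)$ is $\kappa$-flat, then $E(h;B_r)\le Cr^\gamma(E(h;B_1)+d(h))$ for $r\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (i) of Proposition \ref{prop:lin}, apply (e), and then apply (d) to $h_j+E_j\ell$. By contradiction, this gives $\lambda>0$ such that any linear $h$ with $|\nabla h-e_n|+E(h;B_1)$ small admits a linear $h'$ with $E(h';B_\lambda)\le\frac12E(h;B_1)$. Iteration gives (a). We take $2\gamma<\min(\gamma_0,1)$.

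Suppose (b) fails for a sequence with $\kappa_j\to0$ and constants $C_j\to\infty$. By (a), $M_j=\sup_rr^{-\gamma}E(h_j;B_r)$ tends to zero. Choose $r_j$ at which half of the supremum is attained; then $r_j\to0$. Let $E_j=M_jr_j^\gamma$. Since $q_j(0)=0$, for each fixed $\rho$ we have $d(h_j;B_{\rho r_j})\le C\rho r_jd(h_j)=o(E_j)$. After rescaling by $r_j$, case (ii) applies on every ball about the origin. The limit satisfies $\|\bar w\|_\rho\le\rho^\gamma$ for all $\rho>0$. Applying (e) on large balls shows that $\bar w$ is linear, and so $\bar w=0$. This contradicts (d) and the choice of $r_j$.
\end{proof}

\section{Unique continuation.}\label{sec:ucp}

The Lie norm on $\C^n$ is $\|x+iy\|=(|x|^2+|y|^2+2|x\wedge y|)^{1/2}$. On the complex span of two orthonormal real vectors it equals $\max|z_1\pm iz_2|$. Let $\hat B_r$ and $\hat B'_r$ be its balls in $\C^n$ and $\C^{n-1}$. We use two classical facts \cite{ACL}. First, a harmonic function $g$ in $B_1$ extends holomorphically to $\hat B_1$, and its homogeneous parts satisfy
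\begin{equation}\label{lie}
|g^{(l)}(z)|\le C(1+l)^C\|z\|^l\int_{B_1}|g| .
\end{equation}
Second, $|(z-y)\cdot(z-y)|\ge(|y|-\|z\|)^2$ for real $y$ with $|y|>\|z\|$.

Extend $q=\nabla h\cdot\nabla h-1$ holomorphically, and define
\[
d^*(h)=\sup\{|q(z)|:z\in\hat B_1,\ h(z)=0\},\qquad e(B_1)=\inf_h\big(\eps(h)+d^*(h)\big),
\]
where $h$ ranges over all harmonic functions in $B_1$. The quantity $r^{n+1}e(B_r(y))$ is monotone under inclusion of balls. We call $u$ \emph{$\kappa$-flat} in $B_1$ if $\big|u-|x_n|\big|\le\kappa$ there. Then $|\tu-x_n|\le C\kappa$, and $\tu=\pm u$ is harmonic for $|x_n|>C\kappa$. Also, $E(x_n;B_1)$ and $e(B_1)$ tend to zero with $\kappa$.

If $h$ is close to $z_n$ on a Lie ball, its complex zero set is a graph $z_n=\Gamma(z')$. Define
\[
\Lc g(z')=\Big(2\nabla h\cdot\nabla g-\frac{\del_nq}{\del_nh}\,g\Big)(z',\Gamma(z')).
\]
For small $g$, Taylor's formula shows that the function $q$ of $h+g$, restricted to the zero graph of $h+g$, is
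\begin{equation}\label{linq}
q(z',\Gamma(z'))+\Lc g(z')+O(\|g\|_{C^2}^2).
\end{equation}
By \eqref{id4}, a point $y\in Z$ contributes to $\Lc N_\rho$ through the kernel
\[
K(\cdot,y)=\Lc\big[-\nabla h(y)\cdot\nabla_y\big(b(y)G(\cdot-y)\big)\big].
\]
Let $\Xi_kg$ be the average over the real unit sphere in $\R^{n-1}$ of the degree $k$ part of the Taylor series of $g$ at $0$. The point of the next lemma is that $\kappa$ does not depend on $k$.

\begin{lemma}\label{lem:kernel}
For each small $\theta>0$ there is $\kappa>0$ with the following property. Suppose $h$ is harmonic and $|h-z_n|\le\kappa$ on $\hat B_{e^{4\theta}}$, and $y$ is a real zero of $h$ with $|y'|=1$. Then $\Xi_kK(\cdot,y)\le-ck$ for all even $k\ge2$.
\end{lemma}

\begin{proof}
Write $D=(z'-y')\cdot(z'-y')$. Since $|\Gamma(z')-\Gamma(y')|\le C_\theta\kappa|z'-y'|$, differentiating $G$ gives
\begin{equation}\label{Kexp}
K(z',y)=-c_nD^{-n/2}+O_\theta(\kappa)|z'-y'|^{-n},\qquad c_n>0.
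\end{equation}
This holds near $z'=0$, and along any analytic continuation in $\hat B'_{e^{3\theta}}$ on which $|D|\ge c_\theta|z'-y'|^2$. The mean of $D^{-n/2}$ over the real sphere of radius $\rho<1$ is ${}_2F_1(\frac n2,\frac32;\frac{n-1}2;\rho^2)$, whose coefficient of $\rho^k$ is at least $ck$ for even $k$. Let $J(\rho)$ be the spherical mean of the remainder in \eqref{Kexp}. It is even, holomorphic near $0$, and real for real $\rho$. We estimate its coefficients by a contour argument, as in \cite{FO}.

For small $\rho$, write the mean in polar coordinates about $y'$. Thus $z'=\rho(y'\cos\beta+e\sin\beta)$, with $e\perp y'$ a unit vector, $0\le\beta\le\pi$, and weight $\sin^{n-3}\beta$. By Cauchy's theorem we may replace $\beta$ by $\tilde\beta=\beta-i\theta\sin\beta$. With $\rho=e^{t+ia}$ we then have
\[
D=\big(1-e^{t-\theta\sin\beta+i(a-\beta)}\big)\big(1-e^{t+\theta\sin\beta+i(a+\beta)}\big).
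\]
Now let $0\le a\le\pi/2$ and $t<\frac\theta2\sin a$. Then $\|z'\|\le e^{2\theta}$, and neither factor lies in $(-\infty,0]$. Each factor has modulus at least $c_\theta(|\rho-1|+\beta)$. This is clear for the second factor, and for the first when $|a-\beta|\ge a/10$. When $|a-\beta|<a/10$, it follows from $\theta\sin\beta-t\ge c(\theta a+|t|)$. Also, $|z'-y'|\le C(|\rho-1|+\beta)$. So \eqref{Kexp} applies, and the deformed integral continues $J$ to this region, with
\[
|J(\rho)|\le C_\theta\kappa\int_0^\pi\frac{\beta^{n-3}\,d\beta}{(|\rho-1|+\beta)^n}\le\frac{C_\theta\kappa}{|\rho-1|^2}.
\]
By reflection, $J$ is holomorphic for $t<\frac\theta2|\sin a|$, and $|J|\le C_\theta\kappa|\rho^2-1|^{-2}$ there. On the contour $t=\frac\theta2|\sin a|-\frac1k$ we have $|\rho|^{-k}\le3$ and $|\rho^2-1|\ge c(|\sin a|+1/k)$. So the $k$-th coefficient of $J$ is at most $C_\theta\kappa k$ in absolute value.
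\end{proof}

\begin{prop}[Three balls]\label{prop:three}
For each $\vartheta>0$ there are $\kappa>0$ and $C_\vartheta$ with the following property. Suppose $u$ is $\kappa$-flat in $B_1$ and $\tu(0)=0$. Let $k\ge2$ be even, $0<a<1$, and
\[
M=\sup_{a\le r\le1}r^{-k}e(B_r),\qquad\Lambda=C_\vartheta e^{\vartheta k}.
\]
If $M\le1/\Lambda$, then $M\le\Lambda\big(e(B_1)+a^{-k}e(B_a)\big)$.
\end{prop}

\begin{proof}
Let $\theta$ be a small multiple of $\vartheta$, and write $\lesssim$ for inequality up to a factor $C_\theta e^{C\theta k}$. We show that
\[
M\lesssim M_0:=e(B_1)+a^{-k}e(B_a)+M^{1+\alpha}.
\]
The hypothesis $M\le1/\Lambda$ then lets us absorb the last term. It also makes every quantity that is $\lesssim M$ as small as needed. Let $r_i=e^{-i\theta}$. By monotonicity, $r^{-k}e(B_r)\lesssim e(B_1)$ for $r\ge r_{20}$. So, after changing $\theta$ slightly, we may assume that $M>0$ and $a=r_N$ with $N\ge20$.

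\textbf{Step 1.} We find one comparison function for all scales. For $0\le i\le N$ choose $h_i$ attaining $e(B_{r_i})$ to within $M^2r_i^k$. Let $\pi_k$ denote the Taylor polynomial of degree $k$, and put $h=h_0+\pi_k(h_N-h_0)$. Then
\[
h-h_j=\sum_{j\le i<N}\pi_k(h_{i+1}-h_i)-\sum_{i<j}(1-\pi_k)(h_{i+1}-h_i).
\]
The mean of $|h_{i+1}-h_i|$ on $B_{r_{i+1}}$ is at most $CMr_i^{k+1}$. By \eqref{lie}, on $\hat B_{r_{j+1}}$ the terms of the first sum are $\lesssim Mr_j^kr_i$, and those of the second are $\lesssim Mr_j^{k+1}$. So $|h-h_j|\lesssim(1+j)Mr_j^{k+1}$ there. It follows that
\[
\eps(h;B_\rho)+d^*(h;B_\rho)+d(h;B_\rho)\lesssim\eps_\rho:=M\rho^k(1+|\log\rho|),\qquad r_{N+4}\le\rho\le r_3 .
\]
Since $u$ is flat, $h_0$ and hence $h$ are as close to $z_n$ as we wish in $C^3(\hat B_{r_2})$. By \eqref{sup}, $|h(0)|=|v(0)|\ll a$. So the rescalings of $h$ to all these scales are flat. Note that $\eps_\rho^{1+\alpha}\le CM^{1+\alpha}\rho^{k+\alpha}$.

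\textbf{Step 2.} Let $\rho_0=r_{N+3}$ and $\rho_1=r_{10}$. Comparing $h$ with $h_N$ gives $\mu(\rho_0)\lesssim\rho_0^kM_0$. Integrating Lemma \ref{lem:doub} outward from $\rho_0$ gives
\[
m(\rho)\lesssim(\rho/\rho_0)^{1/4}\rho_0^kM_0+M^{1+\alpha}\rho^{k+\alpha},\qquad\rho_0\le\rho\le r_3.
\]
Use the first inequality of that lemma and sum over scales. This yields
\begin{equation}\label{fmom}
\int_{B_{\rho_1}\setminus B_{\rho_0}}f\,|y|^{-k-n}\,dy\lesssim M_0 .
\end{equation}

\textbf{Step 3.} For $\rho_0\le\rho\le\rho_1$ let $Q_\rho(z')=q(z',\Gamma(z'))+\Lc(g_\rho-h)(z')$. This is holomorphic on $\hat B'_{e^{-\theta}\rho}$. By \eqref{repl} and \eqref{linq},
\begin{equation}\label{eQ}
e(B_{e^{-2\theta}\rho})\lesssim\mu(\rho)+\sup_{\hat B'_{e^{-2\theta}\rho}}|Q_\rho|+\eps_\rho^2 .
\end{equation}
For $\rho=\rho_0$ and $\rho=\rho_1$ we have $\mu(\rho)\lesssim\rho^kM_0$. So the rescaled $L^1$ distance from $g_\rho$ to $h_N$, respectively $h_0$, is $\lesssim\rho^kM_0$. By \eqref{linq},
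\begin{equation}\label{ends}
\sup_{\hat B'_{e^{-\theta}\rho}}|Q_\rho|\lesssim\rho^kM_0\qquad\text{for }\rho=\rho_0,\rho_1 .
\end{equation}
For $\rho<\rho'$, the difference $Q_\rho-Q_{\rho'}=\Lc(N_{\rho'}-N_\rho)$ is an integral over the shell $B_{\rho'}\setminus B_\rho$. For $i\le2$ the kernels $\Lc D_y^iG(\cdot-y)$ are holomorphic on $\hat B'_{e^{-\theta}|y|}$, and bounded there by $C_\theta|y|^{1-n-i}$. By Cauchy's estimate, the homogeneous parts satisfy
\begin{equation}\label{shell}
|(Q_\rho-Q_{\rho'})^{(l)}(z')|\le C_\theta\int_{B_{\rho'}\setminus B_\rho}\Big(\frac{e^\theta\|z'\|}{|y|}\Big)^l\,\frac{f+1_Z}{|y|^n}\,dy .
\end{equation}

\textbf{Step 4.} We now use positivity. By \eqref{ends}, $|\Xi_k(Q_{\rho_0}-Q_{\rho_1})|\lesssim M_0$. By \eqref{fmom}, the part of this quantity due to $V_0$ and $V_1$ is $\lesssim M_0$. The remaining part is the integral of $\Xi_kK(\cdot,y)$ over $Z\cap B_{\rho_1}\setminus B_{\rho_0}$. By \eqref{sup}, the distance from $y\in Z$ to $(y',\Gamma(y'))$ is $\lesssim|y|\eps_{|y|}^\alpha$. So replacing $y$ by that point changes the integral by
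\[
\lesssim\int_{Z\cap B_{\rho_1}\setminus B_{\rho_0}}\eps_{|y|}^\alpha|y|^{-k-n}\,dy\lesssim M^{1+\alpha}.
\]
After the replacement, the rescaled Lemma \ref{lem:kernel} bounds the integrand above by $-c|y|^{-k-n}$. Hence \eqref{fmom} also holds with $1_Z$ in place of $f$.

\textbf{Step 5.} It follows that $\mu(\rho)\lesssim\rho^kM_0$ for $\rho_0\le\rho\le\rho_1$. Estimate $Q_\rho^{(l)}$ by \eqref{ends} and \eqref{shell}, starting from $\rho_0$ if $l\le k$ and from $\rho_1$ if $l>k$. In both cases $(\rho/|y|)^l\le(\rho/|y|)^k$ on the shell. So $|Q_\rho^{(l)}|\lesssim e^{-\theta l}\rho^kM_0$ on $\hat B'_{e^{-2\theta}\rho}$. Summing in $l$ and using \eqref{eQ} gives $M\lesssim M_0$.
\end{proof}

In the next statement the exponent in the conclusion does not depend on $A_0$.

\begin{corollary}\label{cor:three}
For each $A_0>1$ there are $\kappa>0$ and $t_*$ with the following property. Suppose $\tu(0)=0$, $0<a\le1/2$, and $t_*\le t\le t'\le A_0t$. Suppose that for all $a\le r\le1$, $u$ is $\kappa$-flat in $B_r$ and $e(B_r)\le\exp(-t)$. If $e(B_{1/2})\ge\exp(-t')$, then $e(B_a)\ge a^{6t'}$.
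\end{corollary}

\begin{proof}
Take $k$ even in $[3t',3t'+2]$ and $\vartheta=1/(10A_0)$. For large $t_*$ we have $100\Lambda^2\le\exp t$. Let $\Phi(r)=r^{-k}e(B_r)$ and $\Phi^*=\sup_{[a,1]}\Phi$. Then $\Phi^*\ge\Phi(1/2)\ge1$ and $\Phi(1)<1/(4\Lambda)$. Let $r$ be the supremum of the radii where $\Phi\ge\Phi^*/(4\Lambda)$. The function $\Phi$ can only jump upward, so $\Phi(r)=\Phi^*/(4\Lambda)$ and $a<r<1$. Proposition \ref{prop:three} applies in $B_r$, since there $M=4\Lambda e(B_r)\le1/\Lambda$. It gives $\Phi^*\le\Phi^*/4+\Lambda\Phi(a)$. Hence $e(B_a)\ge a^k/(2\Lambda)\ge a^{6t'}$.
\end{proof}

\begin{lemma}\label{lem:patch}
There are an integer $J>8$ and $\beta,\kappa,\delta_0>0$ with the following property. If $u$ is $\kappa$-flat in $B_J$, and $e(B_1(y))\le\delta\le\delta_0$ for every zero $y\in B_J$ of $\tu$, then $e(B_8)\le\delta^\beta$.
\end{lemma}

\begin{proof}
Cover $P\cap B_{J/2}$ by boundedly many balls $B_{1/4}(y_i)$ centered at zeros of $\tu$. Take cutoffs $\zeta_i$ supported in $B_{1/2}(y_i)$ whose sum is one on these balls, and take nearly optimal $h_i$ for $B_1(y_i)$. In $B_{J/2}$ we have $\Delta\tu=\sum\zeta_i\Delta(\tu-h_i)$, and the Newtonian potential of this sum is $O(\delta)$ in $L^1(B_J)$. So there is a harmonic $h$ in $B_{J/2}$ with $\int|\tu-h|\le C\delta$.

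Comparison with the $h_i$ near $P$, and interior estimates away from $P$, give $\eps(h;B_8)\le C\delta$. They also give $|q|\le C\delta$ on the real zero set of $h$ in $B_{J/4}$. Thus $q(z',\Gamma(z'))$ is bounded on a polydisk of radius $cJ$ and is $O(\delta)$ at its real points. By the two-constants theorem in each variable, it is at most a power of $\delta$ on the polydisk of half that radius. For large $J$ this polydisk contains $\hat B_8'$.
\end{proof}

\begin{theorem}\label{thm:ucp}
Suppose that $0\in\Sigma$ and the blow-up at $0$ is $|x_n|$. Then either Theorem \ref{thm:main}(b) holds near $0$, or there is $k$ such that $e(B_r)\ge r^k$ for all small $r$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:decay}(a) and \eqref{col}, we may rescale so that $u$ is as flat as we wish in every $B_r$, $r\le4$, and $e(B_r)\le Cr^\gamma$. Let $\ell_i=2^{-i}/(4J)$, $\rho_0=1$ and $\rho_{i+1}=\rho_i-J\ell_i$. Then $\rho_i\downarrow1/2$, and $\rho_i/\ell_i$ is an integer. Define
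\[
t_i(\rho)=-\log\sup\{e(B_{\ell_i}(y)):\ \tu(y)=0,\ |y|\le\rho\}\in(-\infty,\infty].
\]
We may assume that $t_0(1)$ is as large as we wish. Consider the inequality
\begin{equation}\label{fast}
t_i(\rho_{i+1})\ge2t_i(\rho_i).
\end{equation}
Suppose it holds at all indices below $i$. Halving $\ell_i$ lowers $t_i$ by at most a constant, so $t_{i'}(\rho_{i'})\ge(3/2)^{i'}t_0(1)$ for $i'\le i$. At a zero $y$ with $|y|\le\rho_i$, the gradients of nearly optimal functions at successive scales $\ell_{i'}$ then differ by amounts with a small sum. So $u$ is as flat as we wish in $B_r(y)$ for $\ell_i\le r\le1$.

\textbf{Case 1.} \eqref{fast} holds for all $i$. By flatness, $\tu=\pm u$ is harmonic in $B_{1/4}$ away from its zero set. A partition of unity at scale $\ell_i$ shows that $|\int\tu\Delta\zeta|\le C_\zeta\ell_i^{-C}\exp(-(3/2)^i)$ for $\zeta\in C_c^\infty(B_{1/4})$. So $\tu$ is harmonic in $B_{1/4}$, with $\nabla\tu(0)=e_n$, and $u=|\tu|$.

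\textbf{Case 2.} \eqref{fast} fails for a first index $i$. Let $\ell=\ell_i$, $N=\rho_i/\ell$ and $s_j=t_i(j\ell)$. Then $s_j$ is nonincreasing in $j$, and $s_{N-J}<2s_N$. We claim that $s_{j-1}\le20s_j$ for $j=N,\dots,1$. This is clear for $j>N-J$. Let $j\le N-J$, and assume the claim for larger indices, so that $s_j\le20^Js_{j+J}$.

Choose a zero $y$ with $|y|\le j\ell$ and $e(B_\ell(y))\ge\frac12\exp(-s_j)$. By flatness there is a zero $\bar y$ with $|\bar y|\le(j-1)\ell$ and $|y-\bar y|\le3\ell$; we take $\bar y=0$ if $|y|\le3\ell$. Monotonicity and Lemma \ref{lem:patch} give
\[
e(B_{4\ell}(\bar y))\ge\exp(-s_j-C),\qquad e(B_{8\ell}(\bar y))\le\exp(-\beta s_{j+J}).
\]
Apply Corollary \ref{cor:three} in $B_{8\ell}(\bar y)$, with $a=1/8$, $t=\beta s_{j+J}/2$, $t'=s_j+C$, and the fixed constant $A_0=4\cdot20^J/\beta$. It gives $s_{j-1}\le6(s_j+C)\log8\le20s_j$. This proves the claim.

At the last step, $j=1$, we have $\bar y=0$. For all $0<a\le1$,
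\[
e(B_{8\ell a})\le\min\big(a^{-n-1}\exp(-\beta s_{1+J}),\,Ca^\gamma\big)\le\exp(-cs_{1+J}).
\]
So Corollary \ref{cor:three}, with a larger fixed $A_0$, applies for every $a\le1/2$ and gives the polynomial lower bound.
\end{proof}

\section{The energy of the necks.}\label{sec:necks}

In Proposition \ref{prop:lin}, define $I$ using $w$. Then (b) gives
\[
W_w-I=\tfrac12(\mathbf p-2\boldsymbol\tau)(\f).
\]
To use Lemma \ref{lem:freq} we therefore need $\mathbf p\le2\boldsymbol\tau$. Away from the necks this follows from Rellich's identity. Where the zero phase is thick, the necks have small Riesz capacity, and we can isolate them with a tangential variation.

\begin{lemma}\label{lem:neck}
For each small $\eta>0$ there is $\delta>0$ with the following property. Suppose $h$ is $\delta$-flat in $B_2$, $\eps(h;B_2)\le\delta$, and
\[
\nu:=\int_{B_2}f\le\delta\,|Z\cap B_{1/8}(y)|^2\qquad\text{for all }y\in P\cap\overline{B_1}.
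\]
Then
\[
\int_{\{u>0\}}(p-2\tau)\f\le C\eta\nu+C\int_{B_1}uf+C\int_{Z\cap B_1}(|q|+|\Pi\nabla q|).
\]
\end{lemma}

\begin{proof}
We may assume $\nu>0$. Let $a=n-2+\eta$, let $\Lambda=\Lambda(\eta)$ be large, and define
\[
U(x',r)=\frac1\nu\int_{B_2}\frac{f(y)\,dy}{(|x'-y'|^2+r^2)^{a/2}},\qquad\zeta(x',r)=\min\big(1,(U/\Lambda)^\eta\big),\qquad\zeta_0=\zeta(\cdot,0).
\]

\textbf{Step 1.} We claim that, for small $\delta$, $\zeta(x',u(x))=1$ at every $x\in B_1$ with $f(x)>\eta^2$. Suppose instead that $U(x',u(x))<\Lambda$ at such points, along a sequence $\delta\to0$. Constants in this step may depend on $\eta$ and $\Lambda$. Let $\mathcal C_\rho=B_2\cap\{|y'-x'|<\rho\}$. Then
\[
\nu_\rho:=\int_{\mathcal C_\rho}f\le C\nu\rho^a\qquad\text{for }\rho\ge u(x).
\]
Since $f\ge c$ on $B_{cu(x)}(x)$, this gives $u(x)^2\le C\nu$.

Let $\varrho_\rho(y')$ be a standard mollifier of radius $\rho\le1/4$ centered at $x'$. Then $t(\rho)=\int_{Z\cap B_2}\varrho_\rho\,\del_nh$ measures the thickness of $Z$. By hypothesis, $t=t(1/4)$ satisfies $t\to0$ and $\nu=o(t^2)$. Write $\varrho_\rho-\varrho_{\rho/2}=\dv'Y$, with $Y=Y(y')$ supported in $|y'-x'|\le\rho$ and $|Y|\le C\rho^{2-n}$. Let $\xi$ be a cutoff on $\R$ with $\xi(0)=1$, support in $(-\rho,\rho)$, and $|\xi'|\le C/\rho$. Then
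\[
\int\dv'(\xi(\tu)Y)\,\del_nv=\int\del_n(\xi(\tu)Y)\cdot\nabla'v .
\]
The contribution of $Z$ to this identity is $t(\rho/2)-t(\rho)$. The rest is bounded by $C\rho^{1-n}\int\sqrt f$, taken over $\mathcal C_\rho\cap\{u>0,\ |\tu|<\rho\}$. That set has volume at most $C(\rho^n+\nu_\rho)$, because $\del_n\tu\ge\frac12-Cf$ on $\{u>0\}$. Hence
\[
|t(\rho)-t(\rho/2)|\le C(\rho^{2-n}\nu_\rho)^{1/2}+C\rho^{1-n}\nu_\rho .
\]
The sum of these bounds over dyadic $\rho\ge t$ is at most $C(\sqrt\nu+\nu/t)=o(t)$. So $t(\rho)=(1+o(1))t$ at all these scales.

In particular, the mean of $|\nabla v|^2$ on $B_\rho(x)$ is at most $Ct/\rho$. For a large fixed $C_0$, the oscillation of $v$ on $B_\rho(x)$ is therefore at most $\rho/10$ when $C_0t\le\rho\le1/8$. Since $v=-h$ on $Z$, this forces $Z\cap\mathcal C_{2t}\subseteq B_{C_0t}(x)$. Thus $|Z\cap B_{C_0t}(x)|\ge ct^n$.

Now pass to a limit of $u_{x,t}$. The rescaled $f$ tends to zero in $L^1_{\rm loc}$. So the limit depends only on $x_n$, has slope $\pm1$ where it is positive, and has $\chi=0$ where it vanishes. It is convex, and its zero set contains the origin and has positive measure. Near the origin it is therefore either zero or $(\pm x_n)^+$. By Lemma \ref{lem:basic}(a),(b), this contradicts $f(x)>\eta^2$.

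\textbf{Step 2.} Test \eqref{rellich} with $\f\,(1-\zeta(x',u))$, which by Step 1 vanishes where $f>\eta^2$. Since $r|\nabla\zeta(x',r)|\le C\eta$, we get
\[
\int_{\{u>0\}}(p-2\tau)(1-\zeta(x',u))\f\le C\eta\nu+C\int_{B_1}uf .
\]
Here $\zeta(x',u)$ may be replaced by $\zeta_0$ at a cost $C\eta\nu$. Indeed,
\[
0\le\zeta_0-\zeta(x',u)\le\eta\log\big(U(x',0)/U(x',u)\big).
\]
On a ball $B=B_{cu(x)}(x)$ the ratio $U(x',0)/U(x',u)$ has bounded mean, because $a<n-1$. Also, $\sup_Bf$ is at most $C$ times the mean of $f$ on $2B$, because on $2B$ the function $f$ is either subharmonic or bounded below. Summing over a Whitney cover by such balls gives the stated cost.

\textbf{Step 3.} The function $U(\cdot,0)$ is a Riesz potential of order $1-\eta$ in $\R^{n-1}$. Since $\zeta_0$ is a concave nondecreasing function of it, $\zeta_0$ is superharmonic of that order. It also vanishes at infinity. By the Riesz representation theorem \cite[Chapter I]{Lan}, $\zeta_0=\int|x'-z|^{-a}d\lambda(z)$ for a positive measure $\lambda$. Let
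\[
X(x')=\int\Big(\frac{x'-z}{|x'-z|^a}+\frac z{|z|^a}\Big)d\lambda(z).
\]
Then $DX$ is symmetric, and
\[
\dv X=(1-\eta)\zeta_0,\qquad-C\zeta_0\le DX\le\zeta_0 .
\]
Since $X(0)=0$, $X$ is Lipschitz, and $\int_{|x'|<1}\zeta_0\le C\Lambda^{-\eta}$, we can fix $\Lambda$ so that $|X|\le\eta$ in $B_1$. Use $\f\,\Pi X$ in \eqref{id1}; the right side vanishes. Off $Z$ the integrand is at least $(p-2\tau)\zeta_0\f-C(\eta+\delta)f$. On $Z$ it is $O(|q|+|\Pi\nabla q|)$, by \eqref{idZ}. Adding the resulting inequality to that of Step 2 proves the lemma.
\end{proof}

\begin{prop}\label{prop:sign}
In case (ii) of Proposition \ref{prop:lin} we have $\mathbf p\le2\boldsymbol\tau$, and hence $W_w\le I$.
\end{prop}

\begin{proof}
In this case $\int_{Z_j\cap B_1}(|q_j|+|\Pi\nabla q_j|)=o(E_j^2)$, so $|\mathbf p|+\boldsymbol\tau\le C\mathbf f$. By the differentiation theorem, $\mathbf f$-almost every $y$ has the following properties. It is a Lebesgue point for the densities of $\mathbf p$ and $\boldsymbol\tau$. It satisfies $\int_{B_r(y)}|\nabla\bar w|^2=o(\mathbf f(B_r(y)))$. And $\mathbf f(B_{3r}(y))\le C\mathbf f(B_{r/2}(y))$ along a sequence $r\to0$. Let $\f_r=\f((\cdot-y)/r)$ and $\nu_r=\mathbf f(B_r(y))$. We distinguish two cases along this sequence.

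Suppose first that $r^{-2}\int_{B_r(y)}w^2=O(\nu_r)$ along a subsequence. By Proposition \ref{prop:lin}(b),
\[
(\mathbf p+2\boldsymbol\tau)(\f_r)=-2\int w\nabla w\cdot\nabla\f_r-2\int|\nabla w|^2\f_r=o(\nu_r).
\]
So the density of $\mathbf p$ at $y$ is nonpositive.

Otherwise, the Poincar\'e and trace inequalities show that on $P\cap B_{2r}(y)$ the trace of $|w|$ equals a constant $c_r$ up to a relative error $o(1)$ in mean, where $c_r^2r^{n-2}/\nu_r\to\infty$. Fix $\eta$. By Proposition \ref{prop:lin}(a), Lemma \ref{lem:neck} applies to $(u_j)_{y,r}$ when $r$ is small and then $j$ is large. Letting $j\to\infty$ gives $(\mathbf p-2\boldsymbol\tau)(\f_r)\le C\eta\nu_r+o(\nu_r)$.

In both cases the density of $\mathbf p-2\boldsymbol\tau$ at $y$ is nonpositive.
\end{proof}

\section{The dimension of the singular set.}\label{sec:dim}

Let $K$ be the set of points of $\Sigma$ of slope one near which Theorem \ref{thm:main}(b) fails. For $y\in K$, use coordinates in which the blow-up at $y$ is $|x_n|$, and set
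\[
\Ec(y,r)=\inf_h\big(E(h;B_r(y))+d^*(h;B_r(y))\big).
\]
Then $\Ec(y,r/2)\le C\Ec(y,r)$, and $\Ec(y,r)\to0$ as $r\to0$. By \eqref{col}, $e(B_{r/4}(y))\le C\Ec(y,r)$ for small $r$. So Theorem \ref{thm:ucp} gives $k(y)<\infty$ such that
\begin{equation}\label{order}
\Ec(y,r)\ge r^{k(y)}\qquad\text{for small }r.
\end{equation}

\begin{lemma}\label{lem:content}
There is a dyadic number $\lambda=\lambda(n)>0$ such that for all $D>1$, $\beta>n-2$ and $\delta>0$ there is $\kappa>0$ with the following property. If $y\in K$, $u$ is $\kappa$-flat in $B_r(y)$, and $\Ec(y,r)\le D\,\Ec(y,\lambda r)$, then $K\cap B_{\lambda r}(y)$ is covered by finitely many balls whose radii satisfy $\sum r_i^\beta\le\delta(\lambda r)^\beta$.
\end{lemma}

\begin{proof}
Take counterexamples $u_j$ with $y=0$, $r=1$ and $\kappa_j\to0$. Let $E_j=\Ec_j(0,1)$, so that $0<E_j\to0$, and choose $h_j$ with $E(h_j;B_1)+d^*(h_j)\le2E_j$. Along a subsequence, $q_j(z',\Gamma_j(z'))/E_j$ converges on $\hat B'_{1/2}$ to a holomorphic function $\hat q$. By the Cauchy--Kovalevskaya theorem there is a harmonic function $g$ in a ball $B_{8\rho}$, $\rho=\rho(n)$, with $g=0$ and $2\del_ng=-\hat q$ on $P$. Replace $h_j$ by $h_j+E_jg$. By \eqref{linq}, $d^*(h_j;B_{4\rho})=o(E_j)$. Fix $\lambda\le\rho/32$.

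Let $x_j\in K_j\cap B_\lambda$. By Proposition \ref{prop:decay}(a), $\tu_j$ has a gradient at $x_j$; it is a unit vector and tends to $e_n$. Let $\ell_j$ be the affine function for which $h_j+\ell_j$ has the same value and gradient as $\tu_j$ at $x_j$. Then $|\ell_j|:=|\ell_j(x_j)|+|\nabla\ell_j|\to0$. By Proposition \ref{prop:decay}(b),
\[
E(h_j+\ell_j;B_r(x_j))\le Cr^\gamma(E_j+|\ell_j|),\qquad r\le\rho .
\]
The left side is at least $c|\ell_j|-C_rE_j$. Fixing a small $r$, we get $|\ell_j|\le CE_j$. By \eqref{linq}, the function $q$ of $h_j+\ell_j$ equals $2\del_n\ell_j+o(E_j)$ on its complex zero set. It vanishes at $x_j$, so $\del_n\ell_j=o(E_j)$. Hence $d$ and $d^*$ of $h_j+\ell_j$ on $B_\rho(x_j)$ are $o(E_j)$.

Case (ii) of Proposition \ref{prop:lin} therefore applies about $x_j$, and the limit of $\ell_j/E_j$ is even. The choice $x_j=0$ defines a limit $\psi+w$ in $B_{\rho/2}$. Every other choice gives the same odd part $w$.

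Suppose $w\equiv0$. Note that $\psi=O(|x|^2)$ and $\del_n\psi=0$ on $P$. So $h_j+\ell_j+E_j\psi$, with $x_j=0$, still has $d^*=o(E_j)$ and satisfies (ii) on $B_{\rho/4}$, and its limit is zero. Proposition \ref{prop:lin}(d) then gives $\Ec_j(0,\lambda)=o(E_j)$, contrary to the hypothesis. Thus $w\not\equiv0$, and $w$ vanishes on no open set.

Let $K_\infty\subseteq P$ be a Hausdorff limit of the closures of $K_j\cap B_\lambda$. By Propositions \ref{prop:lin}(c) and \ref{prop:sign}, the hypotheses of Lemma \ref{lem:freq} hold for $\operatorname{sgn}(x_n)\,w$ and $K_\infty$. At each $x\in K_\infty$ we have $H(x,r)\le Cr^{2\gamma}$, so $M(x,0+)\ge\gamma$. Hence $\dim K_\infty\le n-2$. Cover the compact set $K_\infty$ by finitely many open balls with $\sum r_i^\beta\le\delta\lambda^\beta$. For large $j$ these balls cover $K_j\cap B_\lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
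Let $S$ be the set of points of $F(u)$ near which neither (a) nor (b) holds. It is relatively closed. The statement is local, so we may assume that $u$ is Lipschitz. By Lemma \ref{lem:basic}(c) and Proposition \ref{prop:deg}, the set $S\setminus\Sigma$ and the set of points of slope zero have dimension at most $n-2$. By Theorem \ref{thm:eps}, $S$ contains no point of $\Sigma$ with slope $s\notin\{0,1\}$. It remains to consider $K$.

Fix $\beta>n-2$ and $D$ large. Let $G_k$ be the set of $y\in K$ that satisfy the hypotheses of Lemma \ref{lem:content} with $\lambda r=2\sqrt n\,2^{-k}$. For small $\delta$ these sets satisfy the hypothesis of Lemma \ref{lem:cover}. At each $y\in K$ the flatness hypothesis holds at all small scales. By \eqref{order} and $\Ec(y,r/2)\le C\Ec(y,r)$, for large $N$ the doubling hypothesis fails for at most $C(1+k(y))N/\log D$ values $k\le N$.

So for each $k_0$, the set $\{y\in K:k(y)\le k_0\}$ lies in $Y_\eta$ with $\eta=C(1+k_0)/\log D$. Letting $D\to\infty$ shows that it has dimension at most $\beta$. Taking the union over $k_0$, and then letting $\beta\downarrow n-2$, completes the proof.
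\end{proof}

\end{document}
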